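\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{$PD_3$-groups with surface subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an orientable $PD_3$-group which does not split is the
fundamental group of a closed 3-manifold if and only if it has a surface
subgroup with the $k$-plane property, for some $k$.
We also characterize the groups of all closed orientable hyperbolic
3-manifolds among $PD_3$-groups, by the way in which their surface subgroups
cross.
The main step is to show that the groups in question are word hyperbolic.
\end{abstract}

\keywords{hyperbolic group, $k$-plane property, $PD_3$-group, surface subgroup}

\subjclass{57P10, 20F67}

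\maketitle

A {\it $PD_3$-group\/} is a group whose classifying space satisfies
Poincar\'e duality in dimension 3.
The decomposition theorems of Turaev, Crisp, Bleile and Hillman
\cite{Tu,Cr00,Bl,Hi20,Hi26} go far towards reducing the study of
$PD_3$-complexes and $PD_3$-pairs to that of such groups, and of their
relative analogues.
What they leave open is Wall's question: is every $PD_3$-group the
fundamental group of a closed 3-manifold? (See \cite{Hi,Wa04}.)

Since the work of Thomas \cite{Th84} and of Kropholler and Roller \cite{KR88},
it has been natural to approach this question through surface subgroups.
The Torus Theorem deals with subgroups isomorphic to $\mathbb{Z}^2$.
For surfaces of higher genus the known criteria assume that the group is
word hyperbolic.
Markovic \cite{Ma13} and Ha\"issinsky \cite{Ha15} recognized the hyperbolic
$PD_3$-groups with sufficiently many quasiconvex surface subgroups,
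and the recent proof of Cannon's Conjecture \cite{OA26} covers all hyperbolic
$PD_3$-groups.
The problem is thus to prove that a $PD_3$-group with no subgroup
$\mathbb{Z}^2$ is hyperbolic.
Kapovich and Kleiner did this for $CAT(0)$ groups \cite{KK07}.

We make no geometric assumption on the group.
A surface subgroup $F$ of a $PD_3$-group $G$ divides the Cayley graph of $G$
into two sides.
Following Hass and Scott \cite{HS92}, we say that $F$ has the
{\it $k$-plane property\/} if no $k$ translates of this partition cross
pairwise.
We say that $G$ {\it splits\/} if it is a proper amalgamated free product or an
HNN extension.
Our main result (Theorem \ref{main}) is that
{\it an orientable $PD_3$-group which does not split is a $3$-manifold group
if and only if it has a surface subgroup with the $k$-plane property,
for some $k$}.
This characterizes the groups of the aspherical non-Haken 3-manifolds.
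One surface suffices, and it need not be assumed undistorted or filling.
Nor do we assume that $G$ is finitely presentable, or that it has a proper
subgroup of finite index.
Theorem \ref{kleinian} is a similar characterization for all closed orientable
hyperbolic 3-manifolds.
Cannon's Conjecture is used only at the last step, after hyperbolicity has
been proved.

This is not a complete answer to Wall's question.
We have not been able to remove the $k$-plane hypothesis,
and we do not identify the pieces when $G$ splits.

In \S1 and \S2 we set up the half-spaces determined by surface subgroups.
In \S3 we use Poincar\'e duality to show that, in the absence of
$\mathbb{Z}^2$, no element other than 1 stabilizes a long chain of
half-spaces.
In \S4 we show that a least area filling of a loop of length $L$ passes
through only $O(L)$ of the translates of $F$,
and in \S5 we prove that a cut which passes through boundedly many of them
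has a negligible side.
These results are combined in \S6 to give a linear isoperimetric inequality.
The main theorems are in \S7, and in \S8 we discuss the hypotheses.

\section{walls and half-spaces}

Throughout, $G$ is an orientable $PD_3$-group.
It is torsion free, of type $FP$, and has one end.
We call $G$ {\it atoroidal\/} if it has no subgroup $\mathbb{Z}^2$.
A {\it surface group\/} is the fundamental group of an aspherical closed
surface. We shall quote three results on subgroups of $G$.

\begin{enumerate}
\item[(T)] If $G$ is not atoroidal then it splits, or is the group of a closed
Seifert fibred 3-manifold \cite{Kr90,DS00,Bo04,Ca07}.
\item[(C)] If $g,c\in G$, $c\not=1$ and $gc^pg^{-1}=c^q$ then $p=\pm q$
\cite{Ca07}.
\item[(K)] Let $H<G$ be finitely presentable, with one end and of infinite
index. Then $H$ is the ambient group of a $PD_3$-pair of groups with non-empty
boundary. The peripheral subgroups are the stabilizers of the deep components
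of the complement of a large neighbourhood of $H$ \cite{KK05}.
In particular, if $\chi(H)=0$ then $H$ contains $\mathbb{Z}^2$.
\end{enumerate}

Let $\Gamma$ be a Cayley graph of $G$ for a finite generating set, with $G$
acting on the left, and let $B(x,r)$ be the ball of radius $r$ about $x\in G$.
If $A\subseteq G$ let $A^*=G\setminus A$, let $\delta A$ be the set of edges
from $A$ to $A^*$, and let $\partial A$ be the set of their endpoints.
If $F<G$, a set is {\it $F$-finite\/} if it lies within a bounded distance
of $F$.

Chains and cochains have coefficients $\mathbb{F}_2$.
We extend the cellular chain complex of $\Gamma$ to a resolution $C_*$ of
$\mathbb{F}_2$ by finitely generated based free $\mathbb{F}_2[G]$-modules,
with $C_2$ generated by 2-cells attached along loops in $\Gamma$.
Poincar\'e duality gives an equivariant chain homotopy equivalence
\[
\mathcal{D}:C_*\to C_c^{3-*}
\]
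to the complex of finitely supported cochains.
It moves supports by a bounded distance, and so extends to infinite chains.

Let $F<G$ be a surface group. It has infinite index.
The sum of the 2-cells of the universal cover of the surface maps to an infinite
2-cycle $P=\sum_{f\in F}fs$, where $s\in C_2$.
Then $\mathcal{D}P=\delta Y$, for a subset $Y=Y_F$ of $G$ which is unique up to
complement.
Let $M$ be the module of functions from $G$ to $\mathbb{F}_2$ with $F$-finite
support.
Duality and Shapiro's Lemma give
\[
H^1(G;M)\cong H_2(F;\mathbb{F}_2^F)\cong\mathbb{F}_2,
\]
with generator $\mathcal{D}P$.
Hence neither $Y$ nor $Y^*$ is $F$-finite, and each set with $F$-finite
coboundary differs from $\emptyset$, $Y$, $Y^*$ or $G$ by an $F$-finite set.
The complement of any metric neighbourhood of $F$ has finitely many $F$-orbits
of components. It therefore consists of an $F$-finite set and two further
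components, which agree with $Y$ and $Y^*$ up to $F$-finite sets.

Fix a finite, non-empty set $\mathcal{F}$ of surface subgroups, and consider the
sets $gY_F$ and $gY_F^*$, for $g\in G$ and $F\in\mathcal{F}$.
Two such sets $Z$ and $Z'$ {\it cross\/} if each of the four {\it corners\/}
$Z\cap Z'$, $Z\cap Z'^*$, $Z^*\cap Z'$ and $Z^*\cap Z'^*$ contains
arbitrarily large balls.
A {\it half-space\/} is an equivalence class of such sets, under the relation of
having finite Hausdorff distance.
This relation respects complements and crossing.
A {\it wall\/} is a pair $\{Z,Z^*\}$ of half-spaces.
The {\it crossing graph\/} has a vertex for each wall, and an edge for each pair
of walls that cross.
The set $\mathcal{F}$ has the {\it $k$-plane property\/} if no $k$ walls cross
pairwise.

If $\partial Z$ and $\partial Z'$ are sufficiently far apart then one corner is
empty.
Indeed, they then lie in disjoint connected subgraphs, and so we may assume
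that $\partial Z'\subset Z$ and $\partial Z\subset Z'$.
The corner $Z^*\cap Z'^*$ then has empty coboundary.

We call $F$ a {\it virtual fibre\/} if the stabilizer of the half-space
represented by $Y_F$ is not commensurable with $F$.
The next lemma goes back to Kropholler and Roller.

\begin{lemma}
\label{fibre}
If $F$ is a virtual fibre then $G$ has a subgroup $F_0\rtimes\mathbb{Z}$ of
finite index, with $F_0$ of finite index in $F$.
\end{lemma}

\begin{proof}
Let $K$ be the stabilizer. We may assume that $F<K$.
Since $K$ commensurates $F$ and $[K:F]=\infty$, there is a $g\in K$ with $gF$
far from $F$.
After inverting $g$, if necessary, we have $gY\subset Y$.
The translates of the $F$-finite set $Y\setminus gY$ by the powers of $g$
cover $G$.
Hence $[G:K]$ is finite, and $\langle g\rangle$ has finitely many orbits
on $K/F$.
Now $K/F$ is the vertex set of a connected, locally finite $K$-graph.
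This graph is quasi-isometric to a line, and so its spheres have bounded size.
Thus the orbits of $F$ on $K/F$ have bounded size, and the kernel $F_0$ of the
action of $K$ has finite index in $F$.
The subgroup $F_0\langle g\rangle$ is as required.
\end{proof}

{\it From here to the end of \S6 we assume that no member of $\mathcal{F}$ is a
virtual fibre, and that at most $w$ walls can cross pairwise.}

The stabilizer $F_Z$ of a half-space $Z$ is then a surface group.
It is orientable, since $G$ is orientable and $F_Z$ preserves the two sides.
Replacing the members of $\mathcal{F}$ by such stabilizers does not change the
half-spaces.
Thus $Z$ has an $F_Z$-invariant representative, also written $Z$, with
$\delta Z=\mathcal{D}P_Z$, where $P_Z=\sum_{f\in F_Z}fs_Z$.

Each half-space has finitely many representatives.
A point $x$ is {\it $r$-deep\/} in $Z$ if $B(x,r)$ lies in all of them.
The wall $\{Z,Z^*\}$ is {\it $r$-near\/} $x$ if $x$ is $r$-deep in neither $Z$
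nor $Z^*$.
The set of such points $x$ is $F_Z$-finite,
and so the number $n(r)$ of walls which are $r$-near a given point is finite.
For each $r$ there is an $r'$, independent of $Z$, such that
\begin{enumerate}
\item[(H1)] each point which is not $r$-deep in $Z^*$ is within distance $r'$ of
a point which is $r$-deep in $Z$; and
\item[(H2)] any two points which are $r'$-deep in $Z$ are joined by a path whose
vertices are $r$-deep in $Z$.
\end{enumerate}

Two half-spaces are {\it disjoint\/} if, for some $r$, no point is $r$-deep in
both. We write $Z\leq Z'$ if $Z$ and $Z'^*$ are disjoint.

\begin{lemma}
\label{order}
The relation $\leq$ is a partial order, and is reversed by $*$.
If $Z\leq Z'$ then, for each $r$, all sufficiently deep points of $Z$ are
$r$-deep in $Z'$. Moreover,
\begin{enumerate}
\item there is a $D\geq1$ such that disjoint half-spaces never have a common
$D$-deep point;
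\item each interval $[Z,Z']=\{W\mid Z\leq W\leq Z'\}$ is finite.
If the walls of $Z$ and $Z'$ are $r$-near a common point then its size is
bounded in terms of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The second sentence follows from (H1), applied to $Z'^*$.
It implies that $\leq$ is transitive and antisymmetric,
and that at most one of the four pairs of sides of two distinct walls is a
disjoint pair.
If two walls are far apart then this pair corresponds to the empty corner.
The other pairs of walls form finitely many $G$-orbits. This proves (1).

By (1) and (H1) there is a uniform $D'$ such that if $Z\leq W$ then each
$D'$-deep point of $Z$ lies in $W$.
Join a $D'$-deep point of $Z$ to a $D'$-deep point of $Z'^*$ by a path.
The wall of each $W\in[Z,Z']$ is 1-near some vertex of the path.
If the walls of $Z$ and $Z'$ are $r$-near a common point then (H1) bounds the
length of the shortest such path.
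\end{proof}

If $Z$ and $Z'$ are not disjoint, and $Z^*$ and $Z'^*$ are not disjoint,
then $Z$ and $Z'$ are comparable or cross.
We call a set of half-spaces {\it coherent\/} if every two of its members
satisfy these two conditions. For example, intervals are coherent.
Antichains in a coherent set have at most $w$ members, and so
\begin{equation}
\label{chain}
\text{\it a coherent set with more than $wm$ members contains a chain of $m+1$.}
\end{equation}

\section{ultrafilters}

An {\it ultrafilter\/} is a choice of one side of each wall, such that no two
of the chosen half-spaces are disjoint.
If $o$ is an ultrafilter, $Z\in o$ and $Z\leq W$ then $W\in o$.
The ultrafilters form a compact subspace of a product of two-point sets.
Let $d(o,o')\leq\infty$ be the number of walls on which $o$ and $o'$ differ.
This function is lower semicontinuous.

Consider the half-spaces $W$ such that $W\geq Z$ for some $Z$ in which $1$ is
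$D$-deep.
No two of them are disjoint, by Lemma \ref{order},
and they include a side of all but finitely many walls.
If neither $W$ nor $W^*$ has been chosen then $W$ is not disjoint from any
chosen half-space, and we may adjoin it, together with all larger half-spaces.
After finitely many steps we obtain an ultrafilter $v(1)$.
Let $v(x)=xv(1)$, for $x\in G$. Then
\[
Z\in v(x)\quad\text{whenever $x$ is $D$-deep in $Z$.}
\]
In particular, $d(v(x),v(y))$ is finite for all $x,y\in G$.

The ultrafilters at finite distance from $v(1)$ are the vertices of Sageev's
$CAT(0)$ cube complex $X$ \cite{Sa95}.
Its hyperplanes correspond to the walls, and cross exactly when the walls do.
We do not know in advance that $X$ is locally finite, or that $G$ acts properly
or cocompactly.
The next argument is essentially due to Niblo \cite{Ni02}.

We say that $\mathcal{F}$ has {\it finite height\/} if there is an $h$ such that
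$F_{Z_1}\cap\dots\cap F_{Z_h}=1$ for every chain $Z_1<\dots<Z_h$.
An action on a tree is {\it acylindrical\/} if all sufficiently long segments
have trivial pointwise stabilizer.

\begin{lemma}
\label{tree}
If $\mathcal{F}=\{F\}$ and the crossing graph is not connected then $G$ acts on
a tree without a fixed point, and so splits.
If $\mathcal{F}$ has finite height then the action is acylindrical.
\end{lemma}

\begin{proof}
For each component $\mathcal{K}$ of the crossing graph let $X_\mathcal{K}$ be
the union of the carriers of its hyperplanes.
These subcomplexes are connected, cover $X$, and meet each other only in
vertices.
Let $T$ be the bipartite graph in which each $\mathcal{K}$ is joined to the
vertices of $X_\mathcal{K}$.
Then $T$ is a tree, since $X$ is connected and simply connected.

No $\mathcal{K}$ is fixed by $G$, as $G$ is transitive on the walls.
If $G$ fixed a vertex $o$ of $X$ there would be an $r$ such that, for all $x$,
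every wall on which $o$ and $v(x)$ differ is $r$-near $x$.
This fails for $x$ sufficiently deep in a half-space $Z\notin o$.

If two vertices $o,o'$ of $X$ are far apart in $T$ then the coherent finite set
$o\setminus o'$ is large, and so contains a chain of length $h$,
by \eqref{chain}.
An element fixing $o$ and $o'$ has a positive power which fixes this chain,
and so is trivial.
\end{proof}

\section{windows}

In this section we assume also that $G$ is atoroidal.
We fix actions of the groups $F_Y$ on $\mathbb{H}^2$ as cocompact Fuchsian
groups, compatibly with conjugation of half-spaces.
Two non-trivial elements of $F_Y$ are {\it linked\/} if their axes cross.
A {\it window\/} of $Y$ is a non-trivial subgroup $F_Y\cap F_Z$, where $Z<Y$.
The name comes from the characteristic $I$-bundle of a 3-manifold.
The first lemma says that two annuli leaving a plane on the same side,
along lines which cross, cannot lead to disjoint half-spaces.

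\begin{lemma}
\label{linked}
Let $Z<Y$ and $Z'<Y$.
If $c\in F_Y\cap F_Z$ and $c'\in F_Y\cap F_{Z'}$ are linked then $Z$ and $Z'$
are comparable or cross.
\end{lemma}

\begin{proof}
Since $Y^*\leq Z^*$ and $Y^*\leq Z'^*$, it suffices to show that $Z$ and $Z'$
are not disjoint. Suppose that they are.

Let $Q$ be the sum of the terms $fs_Y$ of $P_Y$ for which $f$ carries a base
point of $\mathbb{H}^2$ to the left of the axis of $c'$.
Define a half $Q'$ of $P_{Z'}$ in the same way, using the action of $F_{Z'}$.
The 1-cycles $\partial Q$ and $\partial Q'$ are invariant and finite modulo
$\langle c'\rangle$.
Each represents the non-zero element of $H_1(\langle c'\rangle;\mathbb{F}_2)$,
for it comes from a cycle separating the ends of an annulus
$\langle c'\rangle\backslash\mathbb{H}^2$.
Hence $\partial Q+\partial Q'=\partial S$, for some 2-chain $S$ with
$\langle c'\rangle$-finite support.
There is a function $\sigma:G\to\mathbb{F}_2$ with
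\[
\delta\sigma=\mathcal{D}(Q+S+Q').
\]

The support of $\delta\sigma$ is within a bounded distance of
$\partial Y\cup\partial Z'$.
Very deep points of $Y^*$ are deep in $Z'^*$,
and very deep points of $Z$ are deep in both $Y$ and $Z'^*$.
By (H2), $\sigma$ is constant on the sufficiently deep points of $Y^*$,
and on those of $Z$.
Let $p$ be a path from such a point of $Y^*$ to such a point of $Z$.
As $c$ preserves depth in $Y^*$ and in $Z$, the value $\delta\sigma(c^np)$ is
independent of $n$, while
\[
\mathcal{D}P_Y(c^np)=\delta Y(c^np)=1\quad\text{and}\quad
\mathcal{D}P_{Z'}(c^np)=\delta Z'(c^np)=0.
\]

Let $|n|$ be large.
Then $c^np$ is far from $\langle c'\rangle$, since
$\langle c\rangle\cap\langle c'\rangle=1$, and so $\mathcal{D}S(c^np)=0$.
There is a finite set $E\subset G$, independent of $n$, such that only the terms
$fs_Y$ and $fs_{Z'}$ with $f\in c^nE$ contribute to the values displayed above.
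The elements of $F_{Z'}\cap c^nE$ carry the base point to a subset of
$\mathbb{H}^2$ of bounded diameter, far from the axis of $c'$.
So all or none of these terms belong to $Q'$, and $\mathcal{D}Q'(c^np)=0$.
Since $c$ and $c'$ are linked, the contributing terms of $P_Y$ all belong to
$Q$ for one sign of $n$, and none do for the other sign.
Thus $\delta\sigma(c^np)=\mathcal{D}Q(c^np)$ takes both values, which is a
contradiction.
\end{proof}

We shall use the following theorem of Beeker and Lazarovich \cite{BL}.
{\it A set of primitive closed geodesics on a closed hyperbolic surface is
finite if at most $w$ of their lifts to $\mathbb{H}^2$ can cross pairwise.}
(They bound its size in terms of $w$ and the surface.)

\begin{lemma}
\label{windows}
The non-abelian windows of $Y$ are finitely generated free groups, and fall into
finitely many $F_Y$-conjugacy classes.
The axes of the cyclic windows fall into finitely many $F_Y$-orbits.
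\end{lemma}

\begin{proof}
Let $\Psi=F_Y\cap F_Z$ be a window.
If it had finite index in $F_Y$ it would be a surface group, and so of finite
index in $F_Z$. Then $Z$ would be $Y$ or $Y^*$. Hence $\Psi$ is free.
Let $K(Z)\subset\mathbb{H}^2$ be the convex hull of its limit set,
and let $\Sigma=F_Y\backslash\mathbb{H}^2$.

Suppose that $\Psi$ is not abelian.
The half-spaces $fZ$, for $f\Psi\in F_Y/\Psi$, are distinct.
They are pairwise incomparable, as the intervals $[fZ,Y]$ all have the same
finite size.
If $K(fZ)$ and $K(f'Z)$ have a common interior point then some pair of points of
one limit set separates a pair of points of the other,
since both sets are perfect.
Pairs of fixed points are dense among pairs of limit points,
and so the two windows have linked elements.
By Lemma \ref{linked}, $fZ$ and $f'Z$ cross.
Therefore the map from the interior of $\Psi\backslash K(Z)$ to $\Sigma$ is at
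most $w$-to-one.
Thus $\Psi\backslash K(Z)$ has finite area, and $\Psi$ is finitely generated.
Each boundary line of $K(Z)$ is the axis of an element of $\Psi$.

Let $\mathcal{L}$ be the $F_Y$-invariant set of the boundary lines of the hulls
of all windows of $Y$. (If the window is cyclic we take its axis.)
Suppose that boundary lines of $K(Z)$ and $K(Z')$ cross.
If $Z\leq Z'$ then a subgroup of finite index in $F_Y\cap F_Z$ fixes $Z'$,
since $[Z,Y]$ is finite, and so $K(Z)\subseteq K(Z')$.
But no line in $K(Z')$ crosses a boundary line of $K(Z')$.
So $Z$ and $Z'$ are incomparable, and they cross, by Lemma \ref{linked}.
Hence at most $w$ members of $\mathcal{L}$ cross pairwise, and $\mathcal{L}$
has finitely many orbits, by \cite{BL}.

Triangulate $\Sigma$ so that the image of $\mathcal{L}$ lies in the 1-skeleton.
If $\Psi$ is not abelian then $\Psi\backslash K(Z)$ is a complex immersed in
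$\Sigma$, with at most $w$ triangles over each triangle.
There are only finitely many such immersions.
\end{proof}

\begin{theorem}
\label{height}
If $G$ is atoroidal then $\mathcal{F}$ has finite height.
\end{theorem}

\begin{proof}
Let $Y_1>\dots>Y_m$ be a chain such that $\Psi=F_{Y_1}\cap F_{Y_m}\not=1$.
We shall bound $m$.
The rank of $\Psi$ is bounded, by Lemma \ref{windows}.
Each orbit of $\Psi$ on the finite set $[Y_m,Y_1]$ is an antichain, and so has
at most $w$ members.
Let $\Psi_0$ be the intersection of the subgroups of index at most $w$ in
$\Psi$.
Then $\Psi_0$ fixes each $Y_i$, and $[\Psi:\Psi_0]$ is bounded.
If $1<i<m$ then $\Psi_0$ has bounded index in
\[
\Psi\cap F_{Y_i}=(F_{Y_i}\cap F_{Y_m})\cap(F_{Y_i^*}\cap F_{Y_1^*}),
\]
which is the intersection of a window of $Y_i$ with a window of $Y_i^*$.
Finitely generated subgroups of $F_{Y_i}$ are quasiconvex.
Hence the non-trivial intersections of conjugates of two given such subgroups
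are finitely generated, and fall into finitely many conjugacy classes.

Suppose that $\Psi$ is not abelian.
By Lemma \ref{windows}, the pairs $(Y_i,\Psi_0)$ with $1<i<m$ lie in a finite
set of $G$-orbits which does not depend on the chain.
If $m$ is large there are $i<j$ and $g\in G$ with $gY_i=Y_j$ and
$g\Psi_0g^{-1}=\Psi_0$.
No non-zero power of $g$ fixes $Y_i$, since $gY_i<Y_i$.
Therefore $\langle\Psi_0,g\rangle\cong\Psi_0\rtimes\mathbb{Z}$.
This group is finitely presentable, has one end, cohomological dimension 2 and
Euler characteristic 0, and so contains $\mathbb{Z}^2$, by (K).

Suppose instead that $\Psi_0=\langle c\rangle$, and let $A_i$ be the maximal
cyclic subgroup of $F_{Y_i}$ containing $c$.
Again the pairs $(Y_i,A_i)$ lie in a fixed finite set of $G$-orbits.
If $m$ is large there are $i<j$ and $g\in G$ with $gY_i=Y_j$ and
$gA_ig^{-1}=A_j$.
Then $gc^pg^{-1}=c^q$ for some $p,q\not=0$, and $p=\pm q$, by (C).
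As before, no non-zero power of $g$ fixes $Y_i$,
and so $\langle c^p,g^2\rangle\cong\mathbb{Z}^2$.
Since $G$ is atoroidal, $m$ is bounded in both cases.
\end{proof}

\section{least area}

Let $\gamma$ be a loop in $\Gamma$.
It bounds a finite 2-chain, and so $\mathcal{D}\gamma=\delta u$ for some finitely
supported 1-cochain $u$.
We call $u$ a {\it filling\/} of $\gamma$.
Let $|u|$ be the number of edges in its support, and let $V(u)$ be the set of
their endpoints.
The filling is {\it minimal\/} if $|u|$ is least possible.

Passing from 2-chains to 1-cochains makes the exchange argument for least area
surfaces \cite{FHS83} available without error terms.
Minimal almost invariant sets are used in a related way in \cite{NSSS05}.

\begin{lemma}
\label{strict}
Let $Z$ be a half-space and $F=F_Z$.
There is a connected, $F$-invariant set $U$, differing from $Z$ by an $F$-finite
set, such that for every finite non-empty $T\subset U$ there are more edges from
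$T$ to $U\setminus T$ than from $T$ to $U^*$.
\end{lemma}

\begin{proof}
Among the $F$-invariant sets $U$ which differ from $Z$ by an $F$-finite set,
consider those for which $\delta U$ has the least number of $F$-orbits.
Both $U$ and $U^*$ are then connected, for otherwise we could transfer the
$F$-finite components to the other side.
Thus $\delta U$ has no proper non-empty subset which is a coboundary.
Since 1-cocycles are coboundaries, any two edges of $\delta U$ are joined by a
sequence of edges of $\delta U$ in which consecutive terms lie on a common
2-cell.
It follows that if $x\in\partial U$ then $x^{-1}Fx$ is generated by elements
whose lengths are bounded independently of $U$ and $x$.
As $F$ has finite index in its normalizer, $x$ lies in a fixed $F$-finite set.
So there are only finitely many such sets $U$.
We choose one which is minimal with respect to inclusion.

For finite $T\subset U$ let $e(T)$ be the number of edges from $T$ to
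$U\setminus T$, less the number from $T$ to $U^*$.
This is the change in the size of the coboundary when $T$ is removed from $U$,
and
\[
e(T\cup T')+e(T\cap T')\leq e(T)+e(T').
\]
Suppose that $T$ is a minimal non-empty finite set with $e(T)\leq0$.
Then $e(T\cap T')\geq e(T)$, and so $e(T\cup T')\leq e(T')$, for all $T'$.
Since $F$ is residually finite, it has a normal subgroup $F_0$ of finite index
such that the 1-neighbourhood of $T$ embeds in $F_0\backslash\Gamma$.
The same inequality then holds in this quotient graph, for each of the finitely
many images of the sets $fT$, with $f\in F$.
Adjoining these images one at a time, we see that their union has $e\leq0$.
Thus $\delta(U\setminus FT)$ has no more $F$-orbits than $\delta U$,
contrary to the choice of $U$.
\end{proof}

\begin{lemma}
\label{barrier}
There is a $D_1\geq D$ with the following property.
If $u$ is a minimal filling of a loop $\gamma$ of length $L$ then there are at
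most $n(D_1)L$ walls $\{Z,Z^*\}$ such that $V(u)$ has points which are
$D_1$-deep in $Z$ and points which are $D_1$-deep in $Z^*$.
\end{lemma}

\begin{proof}
At most $n(D_1)L$ walls are $D_1$-near a vertex of $\gamma$.
For any other wall, all vertices of $\gamma$ are $D_1$-deep on the same side,
say in $Z^*$.
Let $U$ be the set given by Lemma \ref{strict} for $Z$.
We choose these sets equivariantly, so that the bounds below do not depend
on $Z$.
It suffices to show that $u$ vanishes on all edges with both ends in $U$,
provided that $D_1$ is large enough.

Let $\Gamma_U$ be the union of the edges which meet $U$, and let
$z=\partial b$ be a finite 1-cycle in $\Gamma_U$.
Let $b_1$ be the sum of the cells of $b$ which meet $\Gamma_U$.
The cycle $z+\partial b_1$ lies outside $\Gamma_U$ but within a bounded distance
of it, and hence within a bounded distance of $\partial U$.
Since $F_Z$ is finitely presentable, this cycle bounds a chain within a
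uniformly bounded distance of $\partial U$.
So $z$ bounds a chain $b'$ within a uniformly bounded distance of $U$.
If $D_1$ is large then $u(z)=\mathcal{D}\gamma(b')=0$.

Therefore $u=\delta\tau$ on $\Gamma_U$, for some function $\tau$.
As $u$ has finite support, $\tau$ is constant on the sufficiently deep points of
$Z$, by (H2), and we may assume that it is 0 there.
Each point of $U$ is joined to such a deep point by a path in $U$ of bounded
length, since $U$ is connected and the remaining points form finitely many
$F_Z$-orbits.
Hence $T=\{x\in U\mid\tau(x)=1\}$ is finite.
Replacing $u$ by the filling $u+\delta T$ removes all edges from $T$ to
$U\setminus T$, and adds only edges from $T$ to $U^*$.
Thus $T$ is empty, by Lemma \ref{strict} and the minimality of $u$.
\end{proof}

\section{cuts of bounded radius}

A set $A\subseteq G$ has {\it radius at most $\rho$ on $E$\/} if there is an
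ultrafilter $o$ such that $d(o,v(y))\leq\rho$ for all $y\in\partial A\cap E$.
If $E=G$ we omit it.
We allow $\rho=-1$, which means that $\partial A\cap E$ is empty.
A ball is {\it monochrome\/} if it lies in $A$ or in $A^*$, and its
{\it colour\/} is then 1 or 0, respectively.

If $A_n$ has radius at most $\rho$ on $B(1,n)$, for each $n$, then a subsequence
converges pointwise to a set of radius at most $\rho$.
This follows from the compactness of the space of ultrafilters and the lower
semicontinuity of $d$.

\begin{lemma}
\label{colour}
Suppose that the crossing graph is connected.
For each $\rho\geq-1$ there are integers $r\leq s<R$ such that
\begin{enumerate}
\item if $A$ has radius at most $\rho$ then one of $A$ and $A^*$ contains
arbitrarily large balls, and the other contains no ball of radius $r$;
\item if $A$ has radius at most $\rho$ on $B(x,R)$ then $B(x,s)$ contains a
monochrome ball of radius $r$, and all monochrome balls of radius $r$ in
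$B(x,s+1)$ have the same colour $\chi_A(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that (1) implies (2), for the same $\rho$ and $r$.
We may take $x=1$.
If for each $n$ some set of radius at most $\rho$ on $B(1,n)$ had no monochrome
$r$-ball in $B(1,n)$ then a limit would contradict (1). This gives $s$.
If for each $n$ some set of radius at most $\rho$ on $B(1,n)$ had $r$-balls of
both colours in $B(1,s+1)$ then a limit would again contradict (1).
This gives $R$.

We prove (1) by induction. If $\rho=-1$ then $A$ is $\emptyset$ or $G$.
Let $\rho\geq0$, and let $r,s,R$ and $\chi_A$ be as given by the lemma for
$\rho-1$.
Let $A$ have radius at most $\rho$, with respect to the ultrafilter $o$.
Call a half-space {\it far\/} if it is not in $o$.
Each wall has exactly one far side.

Let $Z$ be far. Alter $o$ by choosing every $W\geq Z$, and call the result
$o_Z$.
This is an ultrafilter, for a half-space which is disjoint from some $W\geq Z$
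has its complement $\geq Z$, and so is not in $o_Z$.
If $y$ is $D$-deep in $Z$ then $v(y)$ contains every $W\geq Z$, and so
\[
d(o_Z,v(y))\leq d(o,v(y))-1.
\]
Hence if $x$ is $(R+D)$-deep in $Z$ then $A$ has radius at most $\rho-1$ on
$B(x,R)$, and $\chi_A(x)$ is defined.
If $x$ and $x'$ are adjacent points of this kind then $\chi_A(x)=\chi_A(x')$,
since $B(x',s)\subseteq B(x,s+1)$.
By (H2) there is a $t$, depending only on $\rho$, such that $\chi_A$ is constant
on the $t$-deep points of each far half-space.

Half-spaces which cross have common $t$-deep points.
Since the crossing graph is connected, the constant is the same for all far
half-spaces. We may assume that it is 1.
There is a wall within a bounded distance of each point of $G$,
and so by (H1) each point is within a bounded distance $t'$ of a $t$-deep point
of a far half-space.
Therefore every ball of radius $t'+s$ meets $A$, and $A^*$ contains no such
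ball.

Finally, let $x_n$ be $(n+D)$-deep in some far half-space.
A limit of the sets $x_n^{-1}A$ has radius at most $\rho-1$, and so has
arbitrarily large monochrome balls.
The same is then true of $A$, and the large ones must lie in $A$.
\end{proof}

\section{the isoperimetric inequality}

A group of type $FP_2$ is word hyperbolic if every loop of length $L$ in its
Cayley graph bounds a 2-chain over $\mathbb{F}_2$ with $O(L)$ cells.
This is Gersten's criterion \cite{Ge96}, in the form for general coefficient
rings given by Kielak and Kropholler \cite{KiKr21}.

\begin{theorem}
\label{hyperbolic}
If $\mathcal{F}$ has finite height and the crossing graph is connected then $G$
is word hyperbolic.
\end{theorem}

\begin{proof}
Let $h$ be as in the definition of finite height, and put
$\rho=2n(D_1)+2wh$.
Let $r,s$ and $R$ be given by Lemma \ref{colour}.
Choose $R_1$ so that, for any loop $\gamma$ and any point $x$ at distance more
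than $R_1$ from $\gamma$, each 1-cycle in $B(x,R+2)$ bounds a chain which misses
the support of $\mathcal{D}\gamma$.
None of these constants depends on $\gamma$.

Let $u$ be a minimal filling of a loop $\gamma$ of length $L$.
We call $x\in G$ {\it good\/} if its distance from $\gamma$ exceeds $R_1$ and
\begin{equation}
\label{good}
d(v(y),v(y'))\leq\rho\quad\text{for all }y,y'\in V(u)\cap B(x,R).
\end{equation}

\smallskip
{\it Step 1. Only $O(L)$ points are not good.}
It is enough to count the points $x$ at which \eqref{good} fails.
Call a half-space {\it far\/} if it is not in $v(1)$.
Let $y,y'\in V(u)\cap B(x,R)$, with $d(v(y),v(y'))>\rho$.
Discard the walls which are $D_1$-near $y$ or $y'$.
There remain more than $2wh$ walls which have $y$ and $y'$ $D_1$-deep on
opposite sides.
After exchanging $y$ and $y'$, if necessary, there are more than $wh$ far
half-spaces $Z$ such that $y$ is $D_1$-deep in $Z$ and $y'$ is $D_1$-deep
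in $Z^*$.
These form a coherent set, by Lemma \ref{order}.
By \eqref{chain} they include a chain
\[
Z_1<\dots<Z_h.
\]
The walls of this chain are all $R$-near $x$.

There are $O(L)$ possibilities for $Z_1$, by Lemma \ref{barrier}.

Given $Z_1$, let $\mathcal{Z}$ be the set of far half-spaces $Z\geq Z_1$ such
that the walls of $Z$ and $Z_1$ are $R$-near a common point.
This set is coherent, since its members are all $\geq Z_1$ and their complements
are all in $v(1)$.
Its chains have bounded length, by part (2) of Lemma \ref{order}.
Hence its size is bounded, by \eqref{chain}.
So there are boundedly many possibilities for $Z_2,\dots,Z_h$.

Given the chain, the tuple $(x^{-1}Z_1,\dots,x^{-1}Z_h)$ determines $x$,
because $F_{Z_1}\cap\dots\cap F_{Z_h}=1$.
Its walls are $R$-near 1, and so there are at most $(2n(R))^h$ possibilities
for $x$. This completes the count.

\smallskip
{\it Step 2. There is a filling of $\gamma$ which vanishes on each edge joining
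two good points.}
Let $x$ be good.
By the choice of $R_1$ there is a set $A$ such that $u=\delta A$ on the edges of
$B(x,R+2)$.
Within this ball $A$ is unique up to complement.
It has radius at most $\rho$ on $B(x,R)$, by \eqref{good}. Let
\[
\tau(x)=1_A(x)+\chi_A(x)\in\mathbb{F}_2.
\]
This does not change when $A$ is replaced by its complement.
Put $\tau(x)=0$ if $x$ is not good.
Then $\tau$ has finite support, since $\tau(x)=0$ if $u$ vanishes on $B(x,R)$.

If $x$ and $x'$ are adjacent good points we may choose the corresponding sets
$A$ and $A'$ to agree on $B(x,R+1)$.
Then $\chi_A(x)=\chi_{A'}(x')$, by part (2) of Lemma \ref{colour}.
Hence $\tau(x)+\tau(x')=1_A(x)+1_A(x')$, which is the value of $u$ on the edge
between them.
Thus $u+\delta\tau$ is a filling as required.

\smallskip
The two steps together give $|u|\leq|u+\delta\tau|=O(L)$.
Let $\mathcal{E}$ be an equivariant chain homotopy inverse to $\mathcal{D}$,
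and let $\mathcal{H}$ be an equivariant chain homotopy from
$\mathcal{E}\mathcal{D}$ to the identity. Then
\[
\gamma=\partial(\mathcal{E}u+\mathcal{H}\gamma).
\]
Since $\mathcal{E}$ and $\mathcal{H}$ are given by finite matrices over
$\mathbb{F}_2[G]$, this chain has $O(L)$ cells.
\end{proof}

\section{recognizing 3-manifold groups}

We now drop the standing assumptions on $\mathcal{F}$.
A word hyperbolic $PD_3$-group has boundary $S^2$ \cite{BM91}.
By the solution of Cannon's Conjecture \cite{OA26}, a hyperbolic group with
boundary $S^2$ acts properly, cocompactly and isometrically on $\mathbb{H}^3$.
Hence a word hyperbolic $PD_3$-group is the group of a closed hyperbolic
3-manifold.

\begin{theorem}
\label{kleinian}
An orientable $PD_3$-group $G$ is the fundamental group of a closed hyperbolic
$3$-manifold if and only if it is atoroidal and has a finite, non-empty set
$\mathcal{F}$ of surface subgroups such that
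\begin{enumerate}
\item $\mathcal{F}$ has the $k$-plane property, for some $k$; and
\item the crossing graph of $\mathcal{F}$ is connected.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that the conditions hold.
If some member of $\mathcal{F}$ is a virtual fibre then $G$ is virtually the
group of an atoroidal surface bundle, by Lemma \ref{fibre},
and so is word hyperbolic, by Thurston's hyperbolization theorem.
Otherwise $G$ is word hyperbolic by Theorems \ref{height} and \ref{hyperbolic}.

Conversely, the group of a closed hyperbolic 3-manifold is atoroidal, and has a
finite set of quasi-Fuchsian surface subgroups for which it acts properly and
cocompactly on the cube complex $X$ \cite{KM12,BW12}.
Then $X$ is finite-dimensional, and so (1) holds.
If (2) failed then some vertex of $X$ would separate two hyperplanes,
as in Lemma \ref{tree}.
This is impossible, for the hyperplanes are unbounded and $X$ has one end.
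\end{proof}

Only finitely many double cosets $FgF$ contain elements $g$ such that $gY_F$
crosses $Y_F$, since crossing walls are a bounded distance apart.
If $F$ is separable there is a subgroup $G_1\geq F$ of finite index which misses
these double cosets.
Then $gY_F$ and $g'Y_F$ do not cross if $gG_1=g'G_1$.
Thus separable surface subgroups have the $k$-plane property, for some $k$.

\begin{theorem}
\label{main}
Let $G$ be an orientable $PD_3$-group.
\begin{enumerate}
\item If $G$ does not split then it is the fundamental group of a closed
$3$-manifold if and only if it has a surface subgroup with the $k$-plane
property, for some $k$.
\item If $G$ is atoroidal and has such a subgroup then either it is the group of
a closed hyperbolic $3$-manifold, or it acts acylindrically on a tree without a
fixed point.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F$ be a surface subgroup with the $k$-plane property,
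and suppose that $G$ is atoroidal.
If $F$ is a virtual fibre, or if the crossing graph of $\{F\}$ is connected,
then $G$ is the group of a closed hyperbolic 3-manifold, as in
Theorem \ref{kleinian}.
Otherwise Theorem \ref{height} and Lemma \ref{tree} give the action on a tree.
This proves (2).
Together with (T), it shows that the condition in (1) is sufficient.

If $G$ is the group of a closed 3-manifold and does not split then the manifold
is aspherical and not Haken.
By geometrization it is Seifert fibred or hyperbolic.
In the first case $G$ contains $\mathbb{Z}^2$, and in the second it has a
surface subgroup by \cite{KM12}.
These subgroups are separable \cite{Sc78,Ag13}, and so have the $k$-plane
property.
\end{proof}

\begin{cor}
Let $P$ be an orientable $PD_3$-complex such that $\pi_1(P)$ is infinite and
does not split. Then $P$ is aspherical, and is homotopy equivalent to a closed
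$3$-manifold if and only if $\pi_1(P)$ has a surface subgroup with the $k$-plane
property, for some $k$.
\end{cor}

\begin{proof}
The group has one end, by Stallings' Theorem, and so $P$ is aspherical,
by Poincar\'e duality. Now apply Theorem \ref{main}.
\end{proof}

\begin{cor}
An orientable $PD_3$-group which has a surface subgroup with the $k$-plane
property has a subgroup of finite index which splits.
\end{cor}

\begin{proof}
Aspherical closed 3-manifolds are virtually Haken \cite{Ag13}.
\end{proof}

A subgroup $H$ has {\it bounded packing\/} if for each $r$ there is a bound on
the number of cosets $gH$ which are pairwise within distance $r$ \cite{HW09}.

\begin{cor}
Let $G$ be an orientable $PD_3$-group which does not split.
Then $G$ is the group of a closed $3$-manifold if either
\begin{enumerate}
\item $G$ acts on a finite-dimensional $CAT(0)$ cube complex with a hyperplane
whose stabilizer is a surface group, and some orbit has points arbitrarily far
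from this hyperplane on both sides; or
\item $G$ has a finitely presentable subgroup $H$ of infinite index which has one
end and bounded packing.
\end{enumerate}
\end{cor}

\begin{proof}
In case (1) let $F$ be the stabilizer.
The preimage of a side of the hyperplane under the orbit map of a vertex has
$F$-finite coboundary, and neither it nor its complement is $F$-finite.
Hence it differs from $Y_F$ or $Y_F^*$ by an $F$-finite set.
Walls which cross correspond to hyperplanes which cross,
and so $F$ has the $k$-plane property for $k$ greater than the dimension.

In case (2) let $F<H$ be a peripheral subgroup given by (K).
The corresponding deep component is a side of $F$, up to an $F$-finite set,
and its translates by $H$ are equal or disjoint.
Hence $gY_F$ and $g'Y_F$ can cross only if $gH\not=g'H$,
and these cosets are then a bounded distance apart.
So $F$ has the $k$-plane property, for some $k$.
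\end{proof}

\section{the role of the hypotheses}

Neither hypothesis of Theorem \ref{hyperbolic} can be omitted.

1) Let $G=\pi_1(\Sigma)\times\mathbb{Z}$, where $\Sigma$ is a closed orientable
hyperbolic surface, and let $F$ be the group of the torus over a filling closed
geodesic.
Then $F$ has the $k$-plane property and is not a virtual fibre,
and the crossing graph is connected.
The centre of $G$ stabilizes every half-space, and $G$ is not hyperbolic.

2) Let $N$ be a cusped orientable hyperbolic 3-manifold of finite volume which
contains an embedded, closed, two-sided totally geodesic surface, with group $F$.
Let $G$ be the group of the double of $N$ along its cusp tori.
Then $F$ is malnormal, so that $\{F\}$ has finite height, and no two walls cross.
Again $G$ is not hyperbolic.

The $k$-plane property holds for all surface subgroups of closed hyperbolic
3-manifolds \cite{RS99}, but fails for some surfaces in graph manifolds
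\cite{RW98}.
A proof that it holds for every surface subgroup of an atoroidal $PD_3$-group
would therefore have to construct a subgroup $\mathbb{Z}^2$ from large families
of pairwise crossing walls.
We do not know how to do this.
By Theorem \ref{main}, such a proof would reduce Wall's question for groups which
do not split to the existence of a single surface subgroup.

\end{document}
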